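# The folk theorem for anonymous random matching with arbitrary observation noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** A finite population is matched in anonymous random pairs to play a finite symmetric game. Each player sees only a noisy private signal of his partner's action. We prove the full minmax folk theorem, in exact sequential equilibrium, for every fixed signal distribution with full support and full rank. No ratings, cheap talk or public randomization are used. This was previously known when observation within a match is perfect or almost perfect.

## 1. The problem and the result

There are $N\ge4$ players, with $N$ even. In each period they are paired by a fresh, uniformly random, unobserved perfect matching. Actions lie in a finite set $A$. A player who plays $a$ against $b$ has expected payoff $g(a,b)$ and receives a signal $y$ from a finite set, with law $Q_b$. Signals are independent given the matching and the actions. A player observes only his own actions and signals. The common discount factor is $\delta$, and repeated-game payoffs are normalized by $1-\delta$.

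We make two assumptions.

- **Full support:** $q:=\min_{b,y}Q_b(y)>0$.
- **Full rank:** the vectors $Q_b$, $b\in A$, are linearly independent.

With two actions, full rank just says that the signal is informative. Put $p=1/(N-1)$ and
$$u_j(a)=p\sum_{i\ne j}g(a_j,a_i),\qquad \mathcal F=\operatorname{conv}u(A^N),\qquad \underline u=\min_{\beta\in\Delta(A)}\max_{a\in A}g(a,\beta).$$

**Theorem.** *Let $v$ be an interior point of $\mathcal F$ with $v_j>\underline u$ for all $j$. For every $\delta$ sufficiently close to $1$, $v$ is a sequential equilibrium payoff.*

The theorem is tight. A player can guarantee $\underline u$ by best responding to the conditional law of his partner's action. Hence the equilibrium payoff set converges to $\{v\in\mathcal F:v_j\ge\underline u\ \forall j\}$ whenever this set has nonempty interior. In particular, the gift-giving prisoner's dilemma has asymptotically efficient equilibria for every error probability in $(0,1/2)$.

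### Previous results

Kandori [8] and Ellison [4] sustain cooperation in the anonymous prisoner's dilemma by contagion. Ellison's efficiency result tolerates vanishing noise. The strongest known result is the folk theorem of Deb, Sugaya and Wolitzky [3]. It covers general stage games with perfect, or almost perfect, observation within a match.

General private-monitoring theorems do not cover fixed noise in this model.

- Hörner and Olszewski [7] require almost perfect monitoring of all opponents.
- Matsushima [9] treats the two-player prisoner's dilemma under a conditional independence assumption. Here the hidden matching correlates the signals.
- Sugaya [14] proves a generic two-player folk theorem. The pairwise identifiability used in many-player versions fails here, since an observer cannot tell which of two identically behaving players deviated.
- Under individual full rank, Sugaya [13] obtains a Nash-threat theorem, but with public cheap talk.
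- Fudenberg and Levine [6] obtain only approximate equilibria.

To my knowledge, the fixed-noise problem was open even for the prisoner's dilemma.

### Method and credit

Our setting, anonymous random matching with fixed noise, follows Xiao and van der Schaar [16], who build on self-generation [1]. They overcome fixed noise by keeping promised payoffs in a small self-generating set and updating them linearly. Punishment is mainly differential, so a bad signal lowers one user's promise relative to the others' and rarely destroys surplus. Their scheme needs a trusted platform that knows identities and keeps ratings.

Our construction has no platform. Player $j-1$ keeps player $j$'s promise, in the block form of [7, 3]. We also borrow review phases [10, 9], secret randomization that hides a test from the tested player [11, 14] (see also [5]), communication through actions [7, 3], and hiding a bit in a parity [15, 2].

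The main difficulty is to keep incentives exact after arbitrarily atypical signals. Three devices achieve this:

1. Secret audits produce statistics about which no other player's signals are informative, to first order.
2. Importance-weighted penalties make one decoding rule optimal for every prior.
3. Witnessed declarations let a player compute rewards, exactly in expectation, as if he knew everyone's records.

## 2. Conventions and reduction to one block

Normalize $|g|\le1$. Name two actions $0$ and $1$, and identify actions with point masses. Full rank gives functions $e_b$ with $\mathbb E_{Q_c}e_b=\mathbf 1\{b=c\}$. Player indices in $j-1$ are cyclic.

Since $v$ is interior and strictly individually rational, we can choose $\gamma\in(0,1)$ together with the following objects.

- For each $m\in\{G,B\}^N$, a periodic sequence of pure profiles $a^1(m),a^2(m),\dots$. Its average payoff to $j$ is at least $v_j+3\gamma$ if $m_{j-1}=G$, and at most $v_j-3\gamma$ if $m_{j-1}=B$.
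- A fully mixed $\beta$ with $\max_a g(a,\beta)\le v_j-3\gamma$ for all $j$.

Fix a fully mixed $\alpha\in\Delta(A)$ with dyadic probabilities. Put $K=3/(pq^2)$ and $K'=3+Kp/q^2$. Choose $\varepsilon>0$ with $4K\varepsilon\le\gamma$ and $2N\varepsilon\le\gamma$, and put $\varepsilon_0=q^4\varepsilon/4$.

We choose a large integer $R$, then a large power of two $L$, and finally $\delta$ close to $1$. Set
$$T=L^{2N+10},\qquad W_i=L^{i+2}\quad(1\le i\le N),\qquad \theta=1/T.$$
Constants $C$ do not depend on $R$ or $L$. The notation $o(\cdot)$ refers to $L\to\infty$ with $R$ fixed.

A quantity is *negligible* if its absolute value is at most $e^{-cL}$ for some $c>0$, uniformly over the histories and strategies considered. "W.h.p." means except with negligible probability. All rewards will be bounded by a polynomial in $L$, so negligible events have negligible effects on expectations.

**Lemma 1.** *Suppose there are a block length $\bar T$, block strategies $\sigma_j^G,\sigma_j^B$, and numbers $V_j^B<\bar Tv_j<V_j^G$. Suppose that for every $\delta$ near $1$ there are rewards $\pi_j$, bounded uniformly in $\delta$, that depend only on player $j-1$'s state $x_{j-1}\in\{G,B\}$ and block history, and satisfy:*

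*(a) $\pi_j\le0$ if $x_{j-1}=G$, and $\pi_j\ge0$ if $x_{j-1}=B$.*

*(b) Against each profile $(\sigma_i^{x_i})_{i\ne j}$, the maximum of $\mathbb E[\sum_{t\le\bar T}\delta^{t-1}u_j(a_t)+\pi_j]$ is $V_j^{x_{j-1}}$, and both $\sigma_j^G$ and $\sigma_j^B$ attain it.*

*Then the Theorem holds for $v$.*

*Proof.* Put $\bar V_j^x=V_j^x/(1-\delta^{\bar T})$. In each block, player $i$ uses $\sigma_i^{x_i}$. At its end, player $j-1$ draws his next state $x'$ so that
$$\mathbb E\bar V_j^{x'}=\bar V_j^{x_{j-1}}+\delta^{-\bar T}\pi_j.$$
This is possible for $\delta$ near $1$, by (a) and because $\bar V_j^G-\bar V_j^B\to\infty$.

By (b) and telescoping, every strategy of $j$ earns at most $\bar V_j^{x_{j-1}}$ in unnormalized terms, and the prescribed one earns exactly this. Draw the initial states independently with $(1-\delta)\mathbb E\bar V_j^{x_{j-1}}=v_j$. This gives a Nash equilibrium with payoff $v$.

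By full support, no signal reveals another player's deviation. Replacing each player's behavior after his own deviations by a best reply therefore gives an outcome-equivalent sequential equilibrium, as in [12]. ∎

## 3. Tools

### Signalling through actions

In a *solo period* there is one designated speaker, and everyone else is told to play $0$. The speaker's signal is then pure noise. We may therefore treat a run of his solo actions as a single move, called a *word*. We also repeatedly use the fact that a player's action does not affect his own current signal.

A *slot* consists of $L$ solo periods. An observer's *level* in a slot is his average of $\sum_{b\ne0}e_b(y)$. He *hears* the slot if the level is at least $pq/8$. Write $Q_\nu=\sum_b\nu(b)Q_b$ and $Q^\lambda=(1-p)Q_0+pQ_\lambda$.

**Transmission of a bit $c$.** There are two slots, numbered $0$ and $1$. The speaker plays $1$ throughout slot $c$ and $0$ throughout the other. These two words are *clean*. An arbitrary word has *reading* $c$ if its fraction of nonzero actions is at least $q/4$ in slot $c$ and below $q/4$ in the other. Some words have no reading.

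An observer *accepts* $c$ if his level is at least $pq/2$ in slot $c$ and at most $pq/8$ in the other. His *guess* is the maximum-likelihood choice between the two clean words.

**Ballot.** There is one slot. The speaker's *type* $\lambda\in\Delta(A)$ is his intended vote, $0$ or $1$. With probability $\theta$, however, he *trembles* and draws $\lambda$ uniformly from $\Lambda\cup\{0\}$, with $\Lambda$ as in Lemma 2. He plays i.i.d. from $\lambda$. An observer guesses $1$ exactly when
$$\sum_{\lambda\in\Lambda}\prod_tQ^\lambda(y_t)\ge\prod_tQ_0(y_t).$$
The correct guess is $0$ for type $0$, and $1$ for every other type.

**Whisper of a bit.** The speaker plays a uniformly random word in $\{0,1\}^L$ whose parity is that bit.

**Lemma 2.** *There is a finite $\Lambda\subset\Delta(A)\setminus\{0\}$ containing $1$ for which the following hold. Let the speaker, an observer $l$ and a player $j$ be distinct, and let everyone other than the speaker and $j$ play $0$. Parts (a) and (b) hold w.h.p. conditional on any actions and signals of $j$.*

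*(a) Whatever $j$ does, $l$ hears a slot in which the speaker always plays $1$, and guesses $1$ in a ballot of type $1$.*

*(b) If $j$ plays $0$, then $l$ does not hear a silent slot. He accepts and guesses the bit of a clean word, and guesses $0$ in a ballot of type $0$.*

*(c) Suppose all nonspeakers play $0$. For any word, w.h.p. $l$ accepts no bit other than its reading, and hears slot $c$ if the reading is $c$. For every ballot type, his guess is correct w.h.p.*

*(d) For any signals of an observer during a whisper, the likelihood ratio of the two bits is negligibly close to $1$.*

*Proof.* Condition on $j$'s actions and signals. The signals of $l$ are then independent, with laws $Q_{\nu_t}$. The conditional probability that $l$ meets the speaker is at least $pq$, because all signal likelihoods lie in $[q,1]$. So $\nu_t(1)\ge pq$ when the speaker plays $1$. Hoeffding's inequality gives the claims about hearing and accepting in (a) and (b).

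For each $\nu$ with $\nu(1)\ge pq$, the function $\log(Q^\nu/Q_0)$ has positive mean under $Q^\nu$ and negative mean under $Q_0$. It therefore has positive mean under $Q_\nu$. By compactness there are a finite set $\Lambda\ni1$ of such distributions and a constant $c>0$ with
$$\max_{\lambda\in\Lambda}\mathbb E_{Q_\nu}\log(Q^\lambda/Q_0)\ge c\qquad\text{whenever }\nu(1)\ge pq.$$
Apply this to the average of the $\nu_t$ to finish (a).

The guess in a transmission compares the sums of $\log(Q^1/Q_0)$ in the two slots. If $j$ plays $0$, their conditional means differ in the correct direction by at least $Lpq\,(Q_1-Q_0)\cdot\log(Q^1/Q_0)$, a positive multiple of $L$. The other claims in (b) and (c) follow from Hoeffding's inequality, applied to log-likelihood ratios and to levels. In (c), the mean level is $p$ times the fraction of nonzero actions.

In (d), the two likelihoods are proportional to
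$$\prod_t(Q_0+Q^1)(y_t)\pm\prod_t(Q_0-Q^1)(y_t).$$
Full support gives $\max_y|Q_0-Q^1|(y)/(Q_0+Q^1)(y)<1$. ∎

### Blind statistics

**Lemma 3.** *Let $i\ne j$. Let the players $l\ne j$ use independent mixed actions $\alpha_l$, with $\alpha_i$ fully mixed. For $f:A\to\mathbb R$, extended linearly, put $\mu(c)=p[f(c)+\sum_{l\ne i,j}f(\alpha_l)]$. There is a statistic $\varphi(a_i,y_i)$ such that:*

*(a) its mean is $f(c)$ when $a_i\sim\alpha_i$ and $i$'s partner plays $c$;*

*(b) $\mathbb E[\varphi\mid a_j,y_j]=\mu(a_j)$ for all $a_j,y_j$.*

*If all players other than $i$ use given pure actions, a single $\varphi$ satisfies (a), and satisfies (b) at those actions for every $j\ne i$.*

*Proof.* Sums over $l$ exclude $i$ and $j$. Let $f_l$ be the average of $f(\alpha_{l'})$ over $l'\notin\{i,j,l\}$. Define
$$F(b,c)=\frac{\mu(c)\big[\alpha_i(b)+\sum_l\alpha_l(b)\big]-\sum_l\alpha_l(b)f_l}{\alpha_i(b)},\qquad \varphi(b,y)=\sum_cF(b,c)e_c(y).$$
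Since $\sum_lf_l=\sum_lf(\alpha_l)$, we have $\sum_b\alpha_i(b)F(b,c)=f(c)$. This is (a).

Let $b_j$ be the action of $j$'s partner. Splitting according to who that partner is gives
$$\mathbb E[\varphi\,\mathbf 1\{b_j=b\}\mid a_j]=p\alpha_i(b)F(b,a_j)+p\sum_l\alpha_l(b)f_l=\mu(a_j)\Pr(b_j=b).$$
As $y_j$ is generated from $b_j$ by independent noise, (b) follows.

This calculation uses only (a) and the column $F(\cdot,a_j)$. At a pure profile, that column depends on $j$ only through $a_j$. Use these columns for the actions played by players other than $i$, and set $F(\cdot,c)=f(c)$ for the remaining actions. ∎

## 4. The block strategies

Identify $G,B$ with bits. Each player has a *mode*, which is either a vector in $\{G,B\}^N$ or the punishment mode $\mathsf P$. Fix a binary code of constant length for the modes.

Each transmission before the final reports has at most one designated *listener*. It also has one designated *witness*, different from the speaker and the listener. The witness notes which bit, if any, he accepts. This *verdict* is used only in the final reports.

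An *announcement* is a transmission with a listener who guesses the bit. Each ballot also has one listener. Immediately after an announcement or ballot, its listener transmits his guess, in a transmission without a listener.

The strategies $\sigma_i^{x_i}$, called the *protocol*, follow this fixed timetable.

**Opening.** Each $i$ transmits $x_i$, without a listener. He then makes three announcements of $x_i$ to each other player. In each one, provided he has not yet trembled within that triple, he trembles with probability $\theta$ and sends the opposite bit.

Player $l$'s initial mode $m$ has $m_l$ equal to his own first bit. For $i\ne l$, $m_i$ is the majority of his three transmitted guesses about $i$.

**Rounds $r=1,\dots,R$.** Each round has five steps.

1. *Check.* Each player transmits the code of his mode to each other player. A listener *flags* if, at some position, he hears the slot opposite to his own code bit.

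2. *Seeds.* Player $i$ divides the $T$ play periods into windows of length $W_i$. Independently for each window, he draws a uniform *audit period* and an *audit action* with law $\alpha$. These are generated by a uniform bit string $s_i$, with $O(\log L)$ bits per window. The players whisper their seeds in the order $1,\dots,N$.

3. *Play.* For $T$ periods, a player in mode $\mathsf P$ plays i.i.d. from $\beta$. A player $i$ in mode $m$ plays his part of $a=a^r(m)$, except that he plays the audit action in each audit period. For $b\in A$, let $\varphi_{i,b}$ be the common statistic of Lemma 3 for $(\alpha,a_{-i})$ and
$$f(c)=p\,\#\{l\ne i:a_l=b\}-\mathbf 1\{c=b\}.$$
Let $S_{i,b}$ be $W_i$ times the sum of $\varphi_{i,b}$ over his audit periods. He *flags in review* if $\max_bS_{i,b}>\varepsilon_0T$.

4. *Counts.* Each player whispers how often he played each action in step 3. We use a code of length $O(\log T)$ in which every string represents a possible count vector.

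5. *Votes.* Each player holds a ballot with each other player as listener. He intends to vote $1$ exactly if he flagged in this round. A player who transmits the guess $1$ for at least two speakers has mode $\mathsf P$ in all later rounds.

**Reports.** A player's *declaration* lists the bits of his transmissions and all his whispered symbols. His *record* adds his state, trembles, ballot types, what he heard in checks, his flags and his verdicts.

First, every $j$ transmits his declaration to $j-1$. Then, for every $j$, each player outside $\{j,j-1\}$ transmits his record to $j-1$.

A record has $O(TL^{-2}\log L)$ bits. There are thus $o(T)$ solo periods, and $\bar T=RT+o(T)$.

**From now on fix $j$.** Put $k=j-1$ and $x=x_k$, and assume that everyone other than $j$ follows the protocol.

**Lemma 4.** *Suppose all players other than $j$ have the same mode $m\ne\mathsf P$ in round $r$, and let $a=a^r(m)$.*

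*(a) Suppose $j$ also follows the protocol in mode $m$. Fix $i\ne j$, and condition on all seeds except $s_i$ and on $j$'s play signals. Then $\max_b|S_{i,b}|\le\varepsilon_0T/2$, except with probability $e^{-cL^2}$.*

*(b) Condition on any history of $j$ before a play period $t_0$ at which his earlier play actions in this round, if any, follow the protocol in mode $m$. Let him continue arbitrarily. Let $D$ count the play periods from $t_0$ onward in which he does not play $a_j$. Then, w.h.p., for all $i\ne j$,*
$$pq^2D-\varepsilon_0T\le S_{i,a_j}\le pq^{-2}D+\varepsilon_0T.\tag{1}$$
*When (1) holds, all $i\ne j$ flag if either $S_{k,a_j}>\varepsilon T$ or $D>N\varepsilon T$.*

*Proof.* By Lemma 2(d), overheard whispers change conditional probabilities negligibly, so we may ignore them in (b). Condition on all seeds except $s_i$. Call a period *crowded* if a player other than $i$ audits in it. There are $o(T)$ crowded periods.

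Given any initial segment of $j$'s signals, $i$'s audits in different windows remain independent. Two choices of an audit change $i$'s action in at most two periods, so their likelihood ratio is at most $q^{-2}$. Hence, for every period $t$,
$$q^2/W_i\le\Pr(i\text{ audits at }t\mid j\text{'s signals})\le q^{-2}/W_i.\tag{2}$$

Consider a window in which $j$ follows the protocol, and condition on all his signals in it. If the audit period is not crowded, the statistic has conditional mean $\mu(a_j)=0$ by Lemma 3(b). By (2), crowded periods contribute $o(T)$ in total to the mean of $S_{i,b}$. The terms are independent and of size $O(W_i)$, and $T/W_i\ge L^2$. Hoeffding's inequality proves (a).

The same argument bounds the contribution of completed windows in (b) by $\varepsilon_0T/2$. The current window contributes $O(W_i)=o(T)$ to both $S_{i,a_j}$ and $D$.

For a noncrowded period $t$ in a later window, condition on earlier windows, on $j$'s history before $t$, and on $i$ auditing at $t$. The audit action still has law $\alpha$. By Lemma 3(a), $\varphi_{i,a_j}$ has mean $p\mathbf 1\{a_{j,t}\ne a_j\}$. So, by (2), the window's expected contribution lies between $pq^2$ and $pq^{-2}$ times its expected contribution to $D$, up to $O(1)$ per crowded period. Azuma's inequality over windows gives (1).

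Finally, $S_{k,a_j}>\varepsilon T$ and (1) give $S_{i,a_j}\ge[q^4(\varepsilon-\varepsilon_0)-\varepsilon_0]T>\varepsilon_0T$. The case $D>N\varepsilon T$ is immediate from (1). ∎

## 5. An ideal reward

The reward will consist of a part $\pi^0$ that $k$ computes from his own observations and a part that depends on the reports.

### The part for solo periods

The quantity $\hat n_b=\mathbf 1\{a_k=b\}+e_b(y_k)/p$ is an unbiased estimate of the number of players choosing $b$. The reward $\pi^0$ is a sum over all solo periods, including the reports. Time $t$ is counted from the start of the block.

If $j$ is not the speaker, period $t$ contributes
$$-\delta^{t-1}p\Big[\sum_b\hat n_bg(0,b)-g(0,0)\Big]-4\Big[\sum_{b\ne0}\hat n_b-\tfrac12\Big].$$
Add $j$'s discounted stage payoff to this. If $j$ plays $0$, the mean is the *speaker term* $-4(\mathbf 1\{\text{speaker's action}\ne0\}-\frac12)$. If he plays anything else, the mean is lower by at least $4-8/3>1$. Speaker terms sum to zero over a clean transmission and have mean zero over a whisper.

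If $j$ is the speaker, $\iota_b^t=\hat n_b-(N-1)\mathbf 1\{b=0\}$ is unbiased for $\mathbf 1\{a_{j,t}=b\}$. Period $t$ contributes $-\delta^{t-1}\sum_b\iota_b^tg(b,0)$, which cancels his expected payoff. In a whisper we also subtract $\sum_{b\notin\{0,1\}}\iota_b^t$. In a transmission we also subtract $\iota_b^t\iota_{b'}^{t+1}$ for each two consecutive periods and each pair $(b,b')$ that matches neither clean word there.

Thus $|\pi^0|=o(T)$. Apart from speaker terms, solo periods are worth zero to $j$ in expectation, except for a **fine** of at least $1$ for each of the following:

- a nonzero action when he is not the speaker;
- an unclean transmission;
- a whispered action outside $\{0,1\}$.

### The ideal game

Player $j$'s *true declaration* $d^*$ lists the readings of his transmissions and, for each of his whisper periods, the symbol $\mathbf 1\{a_{j,t}=1\}$. A declaration is *valid* if:

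- every transmission has a bit;
- each triple of announcements contains at most one bit different from his first bit;
- his check bits encode the mode implied by his transmitted bits.

In the *ideal game* the reports are omitted. Player $j$ receives his discounted payoff, $\pi^0$, and a reward $X$. This reward may depend on $d^*$, on the other players' records without their verdicts, and on $k$'s play-period data and private draws.

Use the following parameters.

| $x$ | sign $\omega$ | target $v^x$ | floor $\underline X$ |
|---|---|---|---|
| $G$ | $-1$ | $v_j+\gamma$ | $-T^3$ |
| $B$ | $+1$ | $v_j-\gamma$ | $T$ |

Let $M=C_1RT$, for a sufficiently large constant $C_1$. If $d^*$ is invalid, set $X=\underline X$. Otherwise $X$ is $\omega\gamma RT/2$ plus one term for each *stage*.

A *main stage* consists of steps 2–4 of a round. The *short stages* are the initial transmissions, the single check transmissions, and the announcements and ballots, each with its transmitted guess.

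### Terms for short stages

A short stage has an *accident* if one of the following occurs.

1. A player other than $j$ trembles.
2. There is a *miss*. Either a check listener other than $j$ fails to hear the slot of the transmitted bit, or a ballot of type $1$ between two players other than $j$ produces the guess $0$.
3. (Only if $x=G$.) A listener other than $j$ guesses an announcement wrongly, hears the wrong slot in a check, or guesses $1$ in a type-$0$ ballot whose speaker is not $j$.

Let $\bar p$ be the probability of an accident under the protocol, given the past and, if $j$ opens the stage with a transmission, given his bit. This number is determined by the records. By Lemma 2, it is at most $\theta$ plus a negligible amount. The stage term is
$$\omega M(\mathbf 1\{\text{accident}\}-\bar p),$$
with two additions.

First, in another player's ballot of type $\lambda$, add $4L(\frac12-\lambda(0))$. This cancels the speaker terms in expectation.

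Second, suppose $x=G$ and $j$ is the listener in a ballot, or in an announcement in which the speaker may still tremble. Call the bit sent in an announcement its type. Every type then has positive probability given the past. Add the *guess score*
$$-M\,\frac{\mathbf 1\{j\text{'s transmitted guess is wrong}\}}{\Pr(\text{realized type}\mid\text{past})}+M\sum_{\text{types }\lambda}\Pr(\text{prescribed guess is wrong}\mid\lambda).\tag{3}$$
The last sum is negligible by Lemma 2.

### Terms for main stages

For $i\ne j$, let $\alpha_{i,t}$ be $i$'s prescribed mixed action, given his mode and seed. In play periods put
$$\iota_b^t=e_b(y_{k,t})/p-\sum_{i\ne j,k}\alpha_{i,t}(b),\qquad \hat u_t=p\sum_b\iota_b^t\sum_{i\ne j}g(b,\alpha_{i,t}).$$
These are unbiased for $j$'s action indicator and expected payoff.

Every main-stage term includes $\sum_t(1-\delta^{t-1})\hat u_t$. This lets us evaluate play by its undiscounted payoff $U$. We take $\delta$ so close to $1$ that these corrections, and the effect of discounting on payoffs, each total at most $1$. The rest of the term, $X_r$, has three cases.

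**Normal case: all $N$ modes equal some $m\ne\mathsf P$.** Let $a=a^r(m)$ and $S=S_{k,a_j}$. Let $\bar S$ be $S$ truncated to $[-\varepsilon T,\varepsilon T]$.

If $x=G$, let $J$ indicate that some player other than $j$ flags in review, and put $M_G=M$. If $x=B$, let $J$ indicate that all of them do, and put $M_B=C_2T$. The constants are chosen so that both $M_G$ and $M_B$ exceed $K\max|S|$.

Call the seeds $s_{<j}=(s_1,\dots,s_{j-1})$ *bad* if, for some $s_j$, the protocol gives
$$\Pr(\text{some }i\ne j\text{ flags in review}\mid s_{\le j})>e^{-L}.$$
Otherwise they are *good*. Bad seeds also count as an accident.

Bad seeds have negligible probability. For $i>j$, Lemma 4(a) bounds the flag probability for every $s_{\le j}$. For $i<j$, replacing $s_j$ by a fixed seed changes $j$'s action in at most $2T/W_j$ periods. Coupling the other periods, this changes $S_{i,b}$ by $O(TW_i/W_j)=o(T)$. So the maximum over $s_j$ of the displayed probability has expectation at most $e^{-cL^2}$, again by Lemma 4(a). Markov's inequality gives the claim.

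Writing $\xi_t$ for $j$'s audit action, define
$$\Xi=K(S-\bar S)-M_xJ,\qquad \rho=-KS-K'\sum_{t\text{ audit of }j}(1-\iota^t_{\xi_t})+\mathbf 1\{\text{good}\}\,\Xi,$$
$$X_r=v^xT+\rho-\mathbb E[U+\rho\mid s_{\le j}]+\omega M\big(\mathbf 1\{\text{bad}\}-\Pr(\text{bad})\big).$$
The expectation is computed under the protocol. There are $o(T)$ audits and $2K\varepsilon\le\gamma/2$. So, with good seeds,
$$\big|X_r+M_xJ-(v^x-u_j(a))T\big|\le\gamma T.\tag{4}$$

**Punishment case: all players other than $j$ have mode $\mathsf P$.** Apply Lemma 3 with $i=k$, all $\alpha_l=\beta$, and $f(c)=\mathbf 1\{c=b\}/p-(N-2)\beta(b)$. This gives statistics $\varphi_b$ with $\mathbb E[\varphi_b\mid a_j,y_j]=\mathbf 1\{a_j=b\}$.

Fix $\kappa>0$ with $\kappa|\varphi_b|\le1$. For each play period, $k$ draws a label that equals $b$ with probability $(1+\kappa\varphi_b)/(2|A|)$, and is blank otherwise. Put
$$z_b=\sum_t\frac{2|A|\,\mathbf 1\{\text{label}_t=b\}-1}{\kappa},\qquad \hat U=\sum_bz_bg(b,\beta).$$
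Given $j$'s entire play history, the labels are independent, and the law of each depends only on his action in that period. Thus the law of $z$ depends only on his count vector $n$, and its mean is $n$. Define
$$\psi(n)=\mathbb E_n\big[(\hat U-v^BT)_+-T^{-2}\|z-n\|^2\big].$$
The first part is negligible, because $\mathbb E_n\hat U\le(v^B-2\gamma)T$. The second does not depend on $n$, by symmetry of the label distributions. With $n'$ the count vector that $j$ whispers, set
$$X_r=v^xT-\min(\hat U,v^BT)-T^{-2}\|z-n'\|^2-\psi(n').$$

**Mixed case: all other mode profiles.** Set $X_r=v^xT-\sum_t\hat u_t$.

### Solving the ideal game

The *net payoff* of a stage is $j$'s discounted payoff in it plus its contributions to $\pi^0$ and $X$, minus $v^xT$ if it is a main stage. After any valid past, "following the protocol" means treating the bits he has transmitted as his state and guesses.

**Lemma 5.** *Condition on the entire past at the start of a stage, with $j$'s declaration valid so far. Any behavior that keeps it valid has expected net payoff at most $0$. The protocol attains $0$.*

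*At any history of $j$, he gains at least $1/2$ by replacing an unclean word with the clean word of the same reading, or a whispered action outside $\{0,1\}$ with $0$.*

*Proof.* In short stages the protocol gives $0$ by construction. We check optimality according to $j$'s role.

*Speaker.* In his own ballot, all actions give $0$. In a transmission, either clean word gives $0$, provided it is valid. An unclean word incurs a fine and improves the accident term only negligibly. For $x=G$, this is because $\bar p$ is negligible. For $x=B$, a miss still has negligible probability by Lemma 2(c).

*Listener.* His actions while listening affect neither his signals nor the accident, so he should play $0$. If the guess is scored, the first term of (3) has expectation $-M\sum_\lambda\Pr(\text{wrong}\mid\lambda)$. The prescribed guess maximizes this, whatever the past. An unclean transmission of a guess only adds a fine.

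*Neither.* Condition on his history at his first nonzero action. Any tremble has already been drawn. Under the protocol, the accident indicator equals the tremble indicator w.h.p., by Lemma 2(a,b). If $x=G$, accidents are penalized, and he cannot bring the first indicator below the second. If $x=B$, the two indicators agree w.h.p. whatever he does, by Lemma 2(a). In both cases the fine exceeds the gain.

In a main stage, no other player's behavior depends on what $j$ does during whispers. Avoiding fines there is therefore optimal, and gives the stated gain. In the mixed case the net payoff then has mean zero for any play.

In the punishment case, $U-\hat U$ has mean zero for any play. Given $j$'s play history, the rest of the net payoff has mean
$$\psi(n)-\psi(n')-T^{-2}\|n-n'\|^2.$$
This is zero if $n'=n$, and at most $-T^{-2}$ plus a negligible amount otherwise. Overhearing other players' counts changes the comparison negligibly, by Lemma 2(d). So truthful counts are optimal, and with truthful counts every way of playing gives exactly $0$.

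In the normal case, the seeds after $s_j$ are independent of everything $j$ knows when he whispers. Every choice of $s_j$, followed by prescribed play, therefore gives exactly $0$.

Now condition on his history at a first deviation in play. The others' play actions are fixed by their seeds, so we can compare the linear terms period by period. By (2) and Lemma 3(a), each deviation changes the expectation of $U+\rho-\mathbf 1\{\text{good}\}\Xi$ by at most
$$2-Kpq^2=-1\ \text{ outside his audits},\qquad 2+Kpq^{-2}-K'=-1\ \text{ at his audits}.$$
Overheard whispers add only a negligible error.

Under prescribed play, $\Xi=0$ w.h.p. by Lemma 4(a). Under any continuation, Lemma 4(b) shows that w.h.p. either $S\le\varepsilon T$ or $J=1$. In both cases $\Xi\le0$. So the deviation loses. ∎

**Lemma 6.** *For suitably large $C_1$, $R$ and $L$:*

*(a) For every valid declaration, $X\ge\underline X+T$. If $x=G$, also $X\le-2T$.*

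*(b) A move that makes the declaration invalid loses at least $1$ relative to following the protocol.*

*(c) Changing one whispered symbol of a valid declaration, with all other data fixed, changes $X$ by at most $H/2$, where $H=L^{N+3}$.*

*Proof.* Apart from terms containing $M$, each main stage contributes at most $CT$ in absolute value, and the short stages contribute $o(T)$ in total. The centering constants containing $M$ also total $o(T)$.

(a) Let $x=G$. We have $X\ge-O(T^2)$, since all type probabilities in (3) are at least a constant times $\theta$. An accident, a scored wrong guess, or $J=1$ with good seeds contributes at most $-M$. Any of these gives $X\le-2T$.

Suppose none occurs. Then all announcements are guessed correctly, and $j$ alters at most one bit per triple. So the initial modes equal a common $m$, with $m_k=G$. Inductively, nobody other than $j$ flags, and only $j$'s ballots can produce the guess $1$. No player enters mode $\mathsf P$, and every round is normal. By (4) and the choice of the periodic sequence,
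$$X\le-\gamma RT/2+CT\le-2T.$$

Let $x=B$. Let $X^{\rm acc}$ be $\gamma RT/2$ plus the terms accumulated up to any point of a valid history. After an accident, $X^{\rm acc}\ge M-CRT\ge3RT+2T$.

Suppose there has been no accident. Normal rounds form an initial segment, and their mode has $m_k=B$. In a mixed round, every player other than $j$ flags in the check. In a normal round with $J=1$, they all flag in review. In either case each of them guesses $1$ for at least $N-2\ge2$ speakers, so all later rounds are punishment rounds. Each punishment round contributes at least $-C$. By (4),
$$X^{\rm acc}\ge\gamma RT/2-CT.\tag{5}$$
For large $R$, this proves (a).

(b) For $x=G$, the floor $-T^3$ suffices. Let $x=B$, and suppose $R'$ play phases remain. By Lemma 5, following the protocol yields at least $X^{\rm acc}+R'v^BT-o(T)$ from the remaining periods and $X$. Here a tremble already made in the current stage is included in $X^{\rm acc}$. An invalid move yields at most $T+o(T)$ plus the remaining play payoffs. If an accident has occurred, the comparison follows from the bound above.

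Otherwise, consider any continuation of $j$. With probability $1-o(1)$, there is no later tremble by the others and no later miss between two of them. Then they all enter mode $\mathsf P$ after any full round in which their modes differ or they all flag. By Lemma 4(b), the remaining rounds consist of:

- a run of consecutive rounds in which the others share a mode $m$ with $m_k=B$, and $j$ departs from $a_j^r(m)$ at most $N\varepsilon T$ times;
- at most two other rounds;
- rounds in which all the others play $\beta$.

Since $2N\varepsilon\le\gamma$, the expected remaining play payoff is at most $R'v^BT+CT$. Now (5) proves (b) for large $R$.

(c) A count symbol changes $X_r$ by $O(1)$. A seed symbol changes one audit. This changes $\rho$ by $O(1)$ and does not affect whether the seeds are good. It changes $\mathbb E[U+\rho\mid s_{\le j}]$ by $O(W_k)$: couple the periods in which $j$'s action is unchanged, and note that $M_x\mathbb E[J\mid s_{\le j}]$ is negligible for good seeds. Finally, $W_k\le L^{N+2}$. ∎

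Lemmas 5 and 6(b), with backward induction, show that the ideal game has value
$$V_j^x=Rv^xT+\omega\gamma RT/2=RT(v_j-\omega\gamma/2).\tag{6}$$
Both $\sigma_j^G$ and $\sigma_j^B$ attain it, for every $x_{-j}$.

Call $j$'s behavior before the reports *tidy* if his transmissions are clean, his whispered actions lie in $\{0,1\}$, and his declaration is valid. Tidy behavior may include any other deviation. The same lemmas give:

> **(M)** In the ideal game, at any tidy history, each continuation that begins with an untidy move is worse by at least $1/2$ than some tidy continuation.

## 6. Implementing the ideal reward

In the actual game, tidiness also requires $j$ to declare truthfully, to send clean words in the reports, and to play $0$ there when he is not the speaker. The bits that he sends to players other than $k$ are unrestricted. They will not affect his expected payoff.

### Verifying the declaration

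Suppose for now that $k$ knows the true records of the players other than $j$, and receives a possibly false declaration $d$ from $j$. We define a reward $\Phi$.

If $d$ is invalid, or the other records are impossible under the protocol, put $\Phi=\underline X$. Otherwise full support makes the records compatible with $d$. So the ideal reward $X(d)$, computed with $d$ in place of $d^*$, satisfies Lemma 6.

Let $d_t$ be the declared symbol in whisper period $t$, and set
$$\hat D=\sum_{t\text{ whisper period of }j}(1-\iota^t_{d_t}),\qquad \Delta=L\sqrt T,\qquad I=\mathbf 1\{|\hat D|\le\Delta\}.$$
The *outcome* of a transmission is the listener's guess in an announcement, and the set of slots he hears in a check. It is empty if there is no listener.

Compute the following numbers as if $j$ had played exactly as declared:

- $p_I=\Pr(I=1)$ and $\bar D=\mathbb E[\hat D\mid I=1]$;
- for each transmission $\tau$ of $j$ before the reports, the probability $p_\tau$ that its witness accepts the declared bit, given the recorded outcome.

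By Hoeffding's inequality, $1-p_I$ and $\bar D$ are negligible. So is $1-p_\tau$, for every outcome: apply Lemma 2(b) to the witness, conditioning on the listener's signals. Define
$$Z=\frac I{p_I}\prod_\tau\frac{\mathbf 1\{\text{the witness of }\tau\text{ accepts the declared bit}\}}{p_\tau},$$
$$\Phi=\underline X+Z\big[X(d)-\underline X-H(\hat D-\bar D)\big].$$
Since $H\Delta=o(T)$, Lemma 6(a) gives, for all data,
$$\Phi\ge\underline X,\qquad\text{and}\qquad \Phi\le-T\ \text{ if }x=G.\tag{7}$$

**Lemma 7.** *Condition on a tidy history of $j$ before the second part of the reports. Let $X^*$ be the ideal reward.*

*(a) If $j$ continues tidily and $d=d^*$, then $\mathbb E\Phi=\mathbb EX^*$.*

*(b) Under any continuation, let $d$ be generated from $j$'s information when he declares and from independent noise. Then, up to a negligible error,*
$$\mathbb E\Phi\le\mathbb EX^*-\Pr(d^*\text{ is valid and }d\ne d^*).$$

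*Proof.* Let $\mathcal G$ contain everything before the reports, except the other players' signals and verdicts during $j$'s transmissions and whispers. Include in $\mathcal G$ the outcomes of those transmissions.

Until the second part of the reports, the omitted signals influence behavior only through these outcomes. Hence, given $\mathcal G$, they are independent across transmissions and whisper periods, with laws determined by $j$'s actions and the outcomes. Moreover, $X^*$ is $\mathcal G$-measurable. Given $\mathcal G$, neither $j$'s history during the declarations nor $d$ reveals anything more about the omitted signals.

In (a), it follows that $\mathbb E[Z\mid\mathcal G]=1$ and $\mathbb E[Z(\hat D-\bar D)\mid\mathcal G]=0$, as required.

In (b), w.h.p. no witness accepts a bit other than the reading of $j$'s word. For the clean words already sent, this holds conditional on $\mathcal G$. For later words it follows from Lemma 2(c). On this event, $\Phi=\underline X$ if $d^*$ is invalid or if $d$ misstates a transmitted bit. Also $\Phi=\underline X$ whenever a witness fails to accept the declared bit. Since $X^*\ge\underline X+T$ for valid $d^*$, these cases satisfy the bound.

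In the remaining case, $d$ and $d^*$ are valid and differ at most in whispered symbols. Condition on $\mathcal G$, $d$ and the verdicts. Let $D$ count the whisper periods in which $j$'s action differs from $d_t$. The declarations differ in at most $D$ symbols, so $X(d)\le X^*+HD/2$. Also $\mathbb E\hat D=D$, and $|\hat D-D|\le\Delta/8$ w.h.p.

If $D\le\Delta/2$, then $I=1$ w.h.p., so $\mathbb E\Phi\le X^*-HD/2$ up to a negligible error. If $D>\Delta/2$, then $\hat D\ge3D/4$ w.h.p., so $\mathbb E\Phi\le\max(\underline X,X^*-HD/4)$ up to a negligible error. As $d\ne d^*$ implies $D\ge1$, both cases give (b). ∎

### Decoding the reports

Player $k$ decodes a reported bit as $c$ if he hears slot $c$ and not the other slot. If some bit fails to decode, put $\tilde\Phi=\underline X$. Otherwise let $\tilde\Phi$ be $\Phi$ evaluated at the decoded reports.

By Lemma 2(a), whatever $j$ does, every bit from another player is w.h.p. either decoded correctly or not decoded at all. By (7), interference can therefore raise $\mathbb E\tilde\Phi$ only negligibly. This holds conditional on any tidy history of $j$.

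It remains to remove the bias caused by decoding errors. Let $h$ be $k$'s data before the reports, including his private draws. For each possible string $w$ of bits addressed to him, put
$$\eta(w,h)=\Phi(w,h)-\mathbb E[\tilde\Phi\mid w,h],$$
assuming clean words and no interference. This is uniformly negligible.

For bit position $s$, let $B_s$ indicate that $k$ hears slot $1$. Let $b_0$ and $b_1$ be its means under the two clean words. They are negligibly close to $0$ and $1$. Put
$$\chi_{s,1}=\frac{B_s-b_0}{b_1-b_0},\qquad \chi_{s,0}=1-\chi_{s,1},\qquad \Gamma=\sum_w\eta(w,h)\prod_s\chi_{s,w_s}.$$
The bits are transmitted with independent noise. So when $w$ is sent cleanly without interference, $\mathbb E[\Gamma\mid w,h]=\eta(w,h)$, and therefore
$$\mathbb E[\tilde\Phi+\Gamma\mid w,h]=\Phi(w,h).\tag{8}$$
There are at most $T$ bits, and $|\chi_{s,0}|+|\chi_{s,1}|$ exceeds $1$ only negligibly. Thus $\Gamma$ is negligible for every realization of the signals.

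### Proof of the Theorem

Set
$$\pi_j=\pi^0+\tilde\Phi+\Gamma.$$
This depends only on $k$'s state and block history. For fixed $R$ and $L$, it is bounded uniformly in $\delta$. By (7) and $|\pi^0+\Gamma|=o(T)$, it has the signs required in Lemma 1(a).

By Lemma 7(a) and (8), every tidy continuation from a tidy history before the reports has exactly its ideal expected payoff. We claim that a first untidy move is always strictly worse than some tidy continuation. There are three cases.

1. *The move occurs before the reports.* By Lemma 7(b) and the bound on interference, its actual payoff exceeds its ideal payoff at most negligibly. By (M), some tidy continuation is better.

2. *The move occurs during the declarations.* Either it incurs a fine, or it is a clean false declaration. A clean false declaration is decoded as sent w.h.p. In both cases, Lemma 7 shows a loss of at least $1$, up to a negligible error.

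3. *The move occurs in the second part of the reports.* It incurs a fine and raises the expectation of $\tilde\Phi+\Gamma$ at most negligibly.

Hence every strategy is weakly worse than a tidy one. A tidy strategy earns its ideal payoff, which is at most $V_j^x$. Both $\sigma_j^G$ and $\sigma_j^B$ are tidy and earn exactly $V_j^x$. This is condition (b) of Lemma 1.

Finally, (6) and $\bar T=RT+o(T)$ give $V_j^B<\bar Tv_j<V_j^G$. The protocol does not depend on which player $j$ was fixed, so Lemma 1 applies. ∎

## 7. Scope

The noise may be arbitrarily large, and the threshold discount factor depends on it and on $N$. Players know their own indices and a common calendar, as in [3].

The proof uses uniform matching, and signals whose law depends only on the partner's action. Non-uniform matching, which [3] allows without noise, is not covered. Neither are signals that depend on the observer's own action, nor errors that are correlated within a match.
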